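\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cP}{\mathcal P}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\title[Homomorphisms of restriction algebras]{Homomorphisms of the restriction algebras of Cantor sets and sets of multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a compact subset of the line and $A(E)$ the algebra of restrictions to $E$ of Fourier transforms of integrable functions. When $E$ is an interval, the Beurling--Helson theorem says that a unimodular function with bounded powers in $A(E)$ is a multiple of a character. We prove that the same conclusion holds locally on every homogeneous self-similar Cantor set, including the middle-thirds set, and on every set each of whose portions carries a nonzero synthesizable pseudofunction. No smallness of the bound is assumed. It follows that the Cantor sets of constant ratios $\xi$ and $\eta$ have isomorphic algebras only if $\xi=\eta$, and that the algebra $A(E)$ always determines the Fourier dimension of $E$.
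\end{abstract}

\maketitle

\section{Introduction}

Let $e_t(x)=e^{2\pi itx}$, and let $E\subset\R$ be compact. Let $A(E)$ be the algebra of functions on $E$ of the form $f=\sum c_je_{t_j}$ with $t_j\in\R$ and $\sum|c_j|<\infty$, normed by the infimum of $\sum|c_j|$. This is the usual quotient of $A(\R)$ by the ideal of functions vanishing on $E$. It contains $\int e_t\,d\sigma(t)$, with norm at most $\|\sigma\|$, for every finite measure $\sigma$. A unimodular $u\in A(E)$ has \emph{bounded powers} if
$$C(u)=\sup_{n\in\Z}\|u^n\|_{A(E)}<\infty .$$
We call $u$ \emph{affine} on a set, with \emph{slope} $\lambda$, if $u=\zeta e_\lambda$ there for a constant $\zeta$. On a perfect compact set, a locally affine function is affine on each member of a finite partition into clopen sets, and so it has bounded powers.

Every unital homomorphism $A(F)\to A(E)$ is continuous and has the form $f\mapsto f\circ\omega$ for a continuous $\omega\colon E\to F$. The functions $e_t\circ\omega$ then have bounded powers. If one of them, with $t\neq0$, is locally affine, then $\omega$ is locally of the form $ax+b$.

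Beurling and Helson \cite{BH} proved that on an interval only affine functions have bounded powers. Cohen \cite{Co} described the homomorphisms for all locally compact abelian groups, and Ohrysko \cite{Oh} recently obtained the sharp quantitative statement on the circle, conjectured by Kahane. For general sets much less is known. De Leeuw and Katznelson \cite{dLK} proved rigidity theorems for homomorphisms \emph{of norm one} when the sets are thick in one of several senses. Thin sets need not be rigid. This is clear for Helson sets, where $A(E)=C(E)$, and other examples were given by McGehee \cite{McG} and Meyer \cite{Me1}. Schneider \cite{Sch} showed that all symmetric Cantor sets with square summable ratios of dissection have isomorphic algebras, and that this condition is in a certain sense best possible. Meyer \cite{Me2} found two symmetric sets with the same arithmetic properties whose algebras are not isomorphic. The description of isomorphisms between restriction algebras is among the unsolved problems collected in \cite[Chapter 13]{GM}. We consider it for the two classical families of sets. Write
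$$E_\xi=\Big\{(1-\xi)\sum_{k\ge0}\varepsilon_k\xi^k:\varepsilon_k\in\{0,1\}\Big\},\qquad 0<\xi<\tfrac12 .$$

\begin{problem}
Does the Beurling--Helson theorem hold, with no restriction on the norm, on the sets $E_\xi$ and on sets of multiplicity? When are $A(E_\xi)$ and $A(E_\eta)$ isomorphic?
\end{problem}

To our knowledge this was open even for $E_{1/3}$. By a \emph{homogeneous Cantor set} we mean a set
$$E=\Big\{\sum_{k\ge1}d_k\theta^{-k}:d_k\in D\Big\},$$
where $\theta>1$, $D\subset\R$ is finite with at least two elements, and distinct sequences of digits give distinct sums.

\begin{theorem}\label{A}
Let $E$ be a homogeneous Cantor set. Every function with bounded powers in $A(E)$ is locally affine. Hence, for any compact $F\subset\R$, every unital homomorphism $A(F)\to A(E)$ is induced by a locally affine map.
\end{theorem}

\begin{theorem}\label{B}
The algebras $A(E_\xi)$ and $A(E_\eta)$ are isomorphic if and only if $\xi=\eta$.
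\end{theorem}

For $T\in A(E)^*$ put $\widehat T(t)=\langle T,e_t\rangle$. Let $X(E)$ be the space of those $T\in A(E)^*$ for which $\widehat T\in C_0(\R)$, the \emph{synthesizable pseudofunctions} on $E$. Let $K(E)$ be the closure of the union of their supports. It is perfect or empty, and it is nonempty exactly when $E$ is an $M_1$-set in the sense of Piatetski-Shapiro (see \cite{KL}). It contains the support of every Rajchman measure on $E$, that is, of every measure whose Fourier transform vanishes at infinity.

\begin{theorem}\label{C}
Let $E\subset\R$ be compact, and let $u$ have bounded powers in $A(E)$. Then the restriction of $u$ to $K(E)$ is locally affine, with at most $C(u)$ distinct slopes.
\end{theorem}

Thus the conclusions of Theorem \ref{A} hold whenever $K(E)=E$. Synthesizability cannot be dropped, since K\"orner \cite{Ko} and Kaufman \cite{Ka} constructed Helson sets which carry nonzero pseudofunctions. Theorem \ref{C} does not contain Theorem \ref{A}, because $K(E_\xi)$ is empty when $1/\xi$ is a Pisot number \cite{Sa}.

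Theorem \ref{A} is proved in \S\S2--3, Theorem \ref{C} in \S4, and Theorem \ref{B} in \S5.

\section{Large Fourier coefficients}

A set of integers is \emph{syndetic} if, for some $\ell$, it meets every block of $\ell$ consecutive integers. We use two elementary facts several times. If $B\subset\Z$ has positive upper Banach density, then $B-B$ is syndetic. If $(t_n)_{n\in\Z}$ is real and $t_{n+m}-t_n-t_m$ is bounded, then $t_n=\lambda n+O(1)$ for some $\lambda$.

In this section $\mu$ is a probability measure on $\R$, $\widehat\mu(t)=\int e_t\,d\mu$, and $(\cdot,\cdot)$ is the inner product of $L^2(\mu)$. We fix an even subadditive function $p\colon\R\to[0,\infty)$ with $p(0)=0$ such that $\widehat\mu(t)\to0$ as $p(t)\to\infty$. We show that if every power of $u$ has a large Fourier coefficient, then the frequencies of such coefficients can be chosen almost additively.

\begin{theorem}\label{quasi}
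Let $u$ be measurable and unimodular, with $\inf_n\sup_t|(u^n,e_t)|>0$. Then there are real numbers $t_n$, $n\in\Z$, such that
$$\inf_n|(u^n,e_{t_n})|>0\qquad\text{and}\qquad\sup_{n,m}p(t_{n+m}-t_n-t_m)<\infty .$$
\end{theorem}

\begin{proof}
For $r\ge1$ let $\cP_r$ be the set of finite sums $\sum c_je_{s_j}$ with $\sum|c_j|\le r$ and $p(s_j)\le r$. Sums, products and conjugates of elements of $\cP_r$ lie in some $\cP_{r'}$, with $r'$ depending only on $r$. The union of the $\cP_r$ is dense in $L^2(\mu)$. By the assumption on $p$, for all $r$ and $\delta>0$ there is $R$ such that
\begin{equation}\label{near}
g\in\cP_r,\quad\Big|\int e_tg\,d\mu\Big|\ge\delta\quad\Longrightarrow\quad p(t)\le R .
\end{equation}
Put
$$\kappa_r(f)=\sup\{|(f,e_tg)|:t\in\R,\ g\in\cP_r,\ \|g\|_2=1\},\qquad \kappa=\sup_r\inf_n\kappa_r(u^n).$$
Then $0<\kappa\le1$. Let $\eta=1/60$, and choose $0<\varepsilon\le\kappa^2/48$ so small that
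\begin{equation}\label{eps}
\frac{2\kappa-4\varepsilon}{\kappa+\varepsilon}-2\varepsilon\ge\sqrt{4-\eta^2}.
\end{equation}
Fix $r$ with $\inf_n\kappa_r(u^n)>\kappa-\varepsilon$. For each integer $j\ge1$ choose $n_j$ with $\kappa_j(u^{n_j})<\kappa+\varepsilon$. Applying the definition of $\kappa_r$ to $u^{n_j+m}$, we find for each $m\in\Z$ a unit vector
$$b_m=u^{-m}e_{s_m}g_m,\qquad g_m\in\cP_r,\qquad (u^{n_j},b_m)>\kappa-\varepsilon .$$
Here $b_m,s_m,g_m$ also depend on $j$.

\emph{Step 1. For fixed $m,m'$ and large $j$, if $|(b_m,b_{m'})|\ge\kappa^2/8$, then $\|b_m-b_{m'}\|_2\le\eta$.}
Choose trigonometric polynomials $P,P'$ within $\varepsilon/r$ of $u^{-m},u^{-m'}$ in $L^2(\mu)$. Then $e_{s_m}Pg_m$ and $e_{s_{m'}}P'g_{m'}$ are within $\varepsilon$ of $b_m$ and $b_{m'}$, so their inner product has modulus at least $\kappa^2/16$. By \eqref{near}, $p(s_m-s_{m'})$ is bounded independently of $j$. Their sum is therefore $e_{s_m}G$ with $G\in\cP_R$, where $R$ is independent of $j$. We have
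$$\|G\|_2\ge|(u^{n_j},e_{s_m}G)|\ge2\kappa-4\varepsilon\ge\kappa,$$
so $G/\|G\|_2\in\cP_j$ for large $j$. By the choice of $n_j$,
$$2\kappa-4\varepsilon\le(\kappa+\varepsilon)\|G\|_2\le(\kappa+\varepsilon)(\|b_m+b_{m'}\|_2+2\varepsilon).$$
Now \eqref{eps} and the parallelogram law give the claim.

\emph{Step 2. Many of the $b_m$ are close together.}
Fix an integer $L>8/\kappa^2$. Among any $L$ of the $b_m$, two have an inner product of modulus at least $\kappa^2/8$. Otherwise their sum would have norm less than $L\kappa/2$, while its inner product with $u^{n_j}$ exceeds $L(\kappa-\varepsilon)$. Pass to a subsequence of the $j$ along which all the limits $d(m,m')=\lim_j\|b_m-b_{m'}\|_2$ exist. By Step 1, $\Z$ is covered by fewer than $L$ closed $d$-balls of radius $\eta$. One of them, say $B$ with centre $m_0$, has positive upper density. So there is $\ell$ such that each $n\in\Z$ can be written
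$$n=m(n)-m'(n)+k(n),\qquad m(n),m'(n)\in B,\quad|k(n)|\le\ell .$$

\emph{Step 3. Choice of the frequencies.}
Let $\chi(z)=z/\max(|z|,\eta)$. For complex $z,w$ we have $\big||w|\chi(z)-w\big|\le2|z-w|+\eta$. Let $\nu$ be the probability measure $|b_{m_0}|^2\mu=|g_{m_0}|^2\mu$. For $m\in B$ and large $j$ we have $\|b_m-b_{m_0}\|_2\le2\eta$, so $\chi(b_m)$ is within $5\eta$ of $b_{m_0}/|b_{m_0}|$ in $L^2(\nu)$. Put $\tau_n=s_{m(n)}-s_{m'(n)}$ and
$$F_n=\chi(b_{m(n)})\overline{\chi(b_{m'(n)})}=u^{-n}e_{\tau_n}\,u^{k(n)}\chi(g_{m(n)})\overline{\chi(g_{m'(n)})}.$$
Then $|F_n|\le1$, and $\|F_n-1\|_{L^2(\nu)}\le10\eta$ for large $j$. Hence, for fixed $n,n'$ and large $j$,
$$\Big|\int F_n\,d\nu\Big|\ge\frac12,\qquad\Big|\int F_nF_{n'}\overline{F_{n+n'}}\,d\nu\Big|\ge\frac12 .$$
These integrals have the form $\int u^{-n}e_{\tau_n}\Psi\,d\mu$ and $\int e_{\tau_n+\tau_{n'}-\tau_{n+n'}}\Psi'\,d\mu$. Each of $\Psi,\Psi'$ is a product of $|g_{m_0}|^2$, of some $u^k$ with $|k|\le3\ell$, and of at most six factors $\chi(g)$ or $\overline{\chi(g)}$ with $g\in\cP_r$. Approximate $\chi$ uniformly on $|z|\le r$ by a polynomial in $z,\bar z$, and these finitely many $u^k$ by trigonometric polynomials. We obtain $R$, independent of $j,n,n'$, such that $\Psi$ and $\Psi'$ are within $1/4$ of elements of $\cP_R$ in $L^1(\mu)$.

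By \eqref{near}, the second integral gives $p(\tau_{n+n'}-\tau_n-\tau_{n'})\le R'$ with $R'$ independent of $j,n,n'$. The first shows that $\tau_n$ is within $p$-distance $R$ of a point of
$$\Lambda_n=\{t:|(u^n,e_t)|\ge c\},\qquad c=1/(4R).$$
Choose $R_0$ so that $|\widehat\mu(t)|\le c^2/2$ when $p(t)>R_0$. As in Step 2, a subset of $\Lambda_n$ whose mutual $p$-distances exceed $R_0$ has at most $2/c^2$ points. Fix a maximal such subset for each $n$. For large $j$, the number $\tau_n$ is within $p$-distance $R+R_0$ of one of its points. After a diagonal extraction this point is eventually independent of $j$. Call it $t_n$. Then $t_n\in\Lambda_n$ and $p(t_{n+n'}-t_n-t_{n'})\le R'+3(R+R_0)$ for all $n,n'$.
\end{proof}

\section{When the set is self-similar}

Let $E$ be a homogeneous Cantor set. Affine changes of variable preserve the norm of $A(E)$, so we may assume $0\in D$. A \emph{cylinder of generation $m$} is the set of points of $E$ whose first $m$ digits are prescribed. It is clopen in $E$ and is an affine copy of $E$. Let $q=\#D$, and let $\mu$ be the measure on $E$ which makes the digits independent and uniform on $D$. Define
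$$p_0(t)^2=\sum_{k\ge1}|e_t(\theta^{-k})-1|^2,\qquad p(t)^2=\sum_{d\in D}p_0(td)^2 .$$
Both $p_0$ and $p$ are even, subadditive and locally bounded. If $|z_d|=1$ and $z_0=1$, then
\begin{equation}\label{var}
1-\Big|\frac1q\sum_dz_d\Big|^2=\frac1{2q^2}\sum_{d,d'}|z_d-z_{d'}|^2\ge\frac1{q^2}\sum_d|z_d-1|^2 .
\end{equation}
So $|\widehat\mu(t)|^2\le\exp(-p(t)^2/q^2)$, and \S2 applies to $\mu$ and $p$.

The arithmetic of $\theta$ enters only in the next lemma. We use Pisot's theorem \cite[Chapter I]{Sa}: if $s\ne0$ and $\sum_{i\ge0}\operatorname{dist}(s\theta^i,\Z)^2<\infty$, then $\theta$ is an algebraic integer whose other conjugates have modulus less than $1$, and $s\in\mathbb Q(\theta)$. The reduction to this theorem is Salem's.

\begin{lemma}\label{linear}
If $p(t_{n+m}-t_n-t_m)$ is bounded, then $p(t_n-\lambda n)$ is bounded for some $\lambda\in\R$.
\end{lemma}

\begin{proof}
If $p(t)\to\infty$ as $t\to\infty$, then $t_{n+m}-t_n-t_m$ is bounded and the lemma follows. Otherwise $p(s_j\theta^{m_j})$ is bounded for some integers $m_j\to\infty$ and some $s_j\to s\in[1,\theta]$. By Fatou's lemma, $\sum_i\operatorname{dist}(sd\theta^i,\Z)^2<\infty$ for each $d\in D$. So $\theta$ is a Pisot number and, after a dilation, $D\subset\Z[\theta]$.

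We first prove the lemma with $p_0$ in place of $p$. Suppose that $p_0(\tau_{n+m}-\tau_n-\tau_m)\le R$, and put $z_k(n)=e_{\tau_n}(\theta^{-k})$. Let $M_m$ be a translation invariant mean in the variable $m\in\Z$. The sequence $M_m[z_k(n+m)\overline{z_k(m)}]$ is positive definite in $n$, so it equals $\int\alpha^n\,d\sigma_k(\alpha)$ for a probability measure $\sigma_k$ on the unit circle $\T$. Then
$$\sum_k\int|\alpha^n-z_k(n)|^2\,d\sigma_k(\alpha)=\sum_kM_m|z_k(n+m)-z_k(n)z_k(m)|^2\le R^2 .$$
It follows that $\sum_k\iint|\alpha^n-\beta^n|^2\,d\sigma_k(\alpha)\,d\sigma_k(\beta)\le2R^2$. Averaging over $n$ gives $\sum_k(\sigma_k\times\sigma_k)\{\alpha\ne\beta\}\le R^2$. So there are $\alpha_k\in\T$ with $\sum_k\sigma_k(\T\setminus\{\alpha_k\})\le R^2$, and
\begin{equation}\label{alpha}
\sum_k|\alpha_k^n-z_k(n)|^2\le5R^2\qquad(n\in\Z).
\end{equation}
Let $\sum_{i=0}^Na_ix^i$ be the minimal polynomial of $\theta$. For $k>N$ we have $\prod_iz_{k-i}(n)^{a_i}=1$. Put $\beta_k=\prod_i\alpha_{k-i}^{a_i}$. By \eqref{alpha}, $\sum_{k>N}|\beta_k^n-1|^2$ is bounded in $n$. Averaging over $n$ shows that $\beta_k=1$ for all large $k$. By \eqref{alpha} with $n=1$, we can write $\alpha_k=e^{2\pi i\gamma_k}$ with real $\gamma_k\to0$. Then $\sum_ia_i\gamma_{k-i}=0$ for large $k$. The solutions of this recurrence are the linear combinations of the sequences $\vartheta^{-k}$, where $\vartheta$ runs over the conjugates of $\theta$. Only the multiples of $\theta^{-k}$ tend to $0$. Hence $\gamma_k=\lambda\theta^{-k}$ for large $k$, and \eqref{alpha} shows that $p_0(\tau_n-\lambda n)$ is bounded.

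Apply this to $\tau_n=t_nd$ for each nonzero $d\in D$. We get $\lambda_d$ such that $p_0(t_nd-\lambda_dn)$ is bounded. Since $p_0(\theta t)\le p_0(t)+2$, multiplication by an element of $\Z[\theta]$ preserves $p_0$-boundedness. Therefore
$$n(d\lambda_{d'}-d'\lambda_d)=d'(t_nd-\lambda_dn)-d(t_nd'-\lambda_{d'}n)$$
is $p_0$-bounded. For $\beta\ne0$ the Ces\`aro means of $p_0(n\beta)^2$ tend to infinity. So $\lambda_d/d$ is independent of $d$, and it is the required $\lambda$.
\end{proof}

For $0<\rho\le1$ let $N_\rho$ be the noise operator on $L^2(\mu)$. Thus $N_\rho f(x)$ is the expectation of $f(y)$, where each digit of $y$, independently, is copied from $x$ with probability $\rho$ and is otherwise chosen uniformly. This operator is self-adjoint and $N_\rho^2=N_{\rho^2}$. Bonami's hypercontractive inequality \cite{Bo}, in the form for finite alphabets \cite[Chapter 10]{OD}, provides $\rho=\rho(q)>0$ such that $\|N_\rho f\|_2\le\|f\|_{4/3}$ for all $f$.

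\begin{lemma}\label{atom}
If $u$ has bounded powers in $A(E)$, then $u$ is affine on a set of positive $\mu$-measure.
\end{lemma}

\begin{proof}
We have $1=(u^n,u^n)\le C(u)\sup_t|(u^n,e_t)|$. By Theorem \ref{quasi} and Lemma \ref{linear}, there are $\lambda$, $c>0$, $R$ and $s_n$ such that $w=ue_{-\lambda}$ satisfies
$$|(w^n,e_{s_n})|\ge c,\qquad p(s_n)\le R\qquad(n\in\Z).$$
Fix $n$ and write $e_{s_n}=\prod_kf_k$, where $f_k=e_{s_n}(d_k\theta^{-k})$ depends only on the $k$th digit. Let $m_k$ and $v_k$ be the mean and variance of $f_k$. Then $\sum v_k\le R^2$. The uniformly convergent product $g=\prod_k(m_k+\rho^{-1}(f_k-m_k))$ satisfies $N_\rho g=e_{s_n}$ and $\|g\|_2^2\le\exp(R^2/\rho^2)$. Hence
$$\|N_\rho w^n\|_2^2\ge c':=c^2\exp(-R^2/\rho^2).$$
Let $x$ have law $\mu$, and let $y$ be obtained from $x$ as in the definition of $N_{\rho^2}$. The left side above is the expectation of $(w(x)\overline{w(y)})^n$. Averaging over $n$, we find that $w(x)=w(y)$ with probability at least $c'$.

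Suppose that every level set of $w$ is $\mu$-null. For any $M$, divide $\T$ into $M$ arcs whose preimages $Z_i$ under $w$ have measure $1/M$. The same probability is then at most
$$\sum_i\|N_\rho1_{Z_i}\|_2^2\le M\cdot M^{-3/2}.$$
This is impossible for large $M$.
\end{proof}

The compact space in the next proof is a concrete form of the generalized characters of an infinite convolution; see \cite{HMP}.

\begin{lemma}\label{clopen}
If $1_Z$ is the pointwise limit on $E$ of a bounded sequence in $A(E)$, then $Z$ differs from a finite union of cylinders by a $\mu$-null set.
\end{lemma}

\begin{proof}
Let $\Omega$ be the compact metrizable space of all families $(z_{k,d},c_m)$, with $k\ge1$, $d\in D$, $m\ge0$, such that
$$|z_{k,d}|=1,\qquad z_{k,0}=1,\qquad|c_m|\le1,\qquad c_{k-1}=c_k\cdot\frac1q\sum_dz_{k,d}.$$
Each $t\in\R$ gives a point of $\Omega$, namely $z_{k,d}=e_t(d\theta^{-k})$ and $c_m=\widehat\mu(t\theta^{-m})$. Let $\mathbf E_m$ be conditional expectation with respect to the first $m$ digits. Then $\mathbf E_me_t=c_m\prod_{k\le m}z_{k,d_k}$. Expansions of the given functions in characters thus define a bounded sequence of measures on $\Omega$. A weak$^*$ limit point $\sigma$ satisfies
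$$\mathbf E_m1_Z=\int_\Omega c_m\prod_{k\le m}z_{k,d_k}\,d\sigma\qquad(m\ge1).$$
On $\Omega$ the sequence $|c_m|$ increases to a limit $\gamma$. Where $\gamma>0$ we have $|c_{k-1}/c_k|\to1$, so $\max_{d,d'}|z_{k,d}-z_{k,d'}|\to0$ by \eqref{var}. By dominated convergence,
$$\varepsilon_k=\int_\Omega\gamma\max_{d,d'}|z_{k,d}-z_{k,d'}|\,d|\sigma|\longrightarrow0 .$$
Changing the $k$th digit changes $\mathbf E_m1_Z$ by at most $\varepsilon_k$. Letting $m\to\infty$, we see that the same holds almost everywhere for $1_Z$. Choose $k_0$ with $\varepsilon_k<1$ for $k>k_0$. Then $1_Z$ is almost everywhere unaffected by a change of any digit beyond the $k_0$th. The zero-one law, applied in each cylinder of generation $k_0$, finishes the proof.
\end{proof}

To pass from a dense open set to all of $E$, we use the easy direction of Grothendieck's double limit criterion \cite{Gr}.

\begin{lemma}\label{order}
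Let $u$ have bounded powers in $A(E)$. Let $(\Delta_{ij})_{i,j\ge1}$ be the entrywise product of finitely many matrices of the form $(u(x_i+y_j)^{\pm1})$, where $x_i+y_j\in E$. Then it is impossible that $\Delta_{ij}=1$ for all $i\le j$ and $\Delta_{ij}\ne1$ for all $i>j$.
\end{lemma}

\begin{proof}
Expanding $u^{\pm n}$ in characters gives $\Delta_{ij}^n=\int\alpha_i\beta_j\,d\sigma_n(\alpha,\beta)$, with uniformly bounded measures $\sigma_n$ on $\T^{\mathbb N}\times\T^{\mathbb N}$. Let $\sigma$ be a weak$^*$ limit point of their Ces\`aro means. Then $\int\alpha_i\beta_j\,d\sigma$ is $1$ if $\Delta_{ij}=1$ and is $0$ otherwise. This matrix consists of the inner products of two bounded sequences in $L^2(|\sigma|)$. Along weakly convergent subsequences, its two iterated limits are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Call a cylinder \emph{good} if $u$ is affine on it. By Lemma \ref{atom}, some set $Z=\{u=\zeta e_\lambda\}$ has positive measure. Its indicator is the pointwise limit of $\frac1N\sum_{n=1}^N(\bar\zeta ue_{-\lambda})^n$. Since $Z$ is closed, Lemma \ref{clopen} shows that $Z$ contains a cylinder. This argument applies to the restriction of $u$ to any cylinder, so every cylinder contains a good one.

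Fix $x_0\in E$, and let $V_m$ be the cylinder of generation $m$ containing $x_0$. Say that $a$ is a \emph{displacement in $(m,m']$} if $x_0+a\in E$ and its digits agree with those of $x_0$ outside the positions $m<k\le m'$. If $a,b$ are displacements in disjoint blocks, then $x_0+a+b$ is the point of $E$ obtained by making both changes of digits. Every cylinder contained in $V_m$ contains at least two points $x_0+a$ with $a$ a displacement in $(m,m']$, once $m'$ is large.

Suppose first that every $V_m$ contains two good cylinders with different slopes. We choose inductively $0=m_0<m_1<\cdots$, displacements $a_i\ne a_i'$ in $(m_{2i-2},m_{2i-1}]$, and displacements $b_i,b_i'$ in $(m_{2i-1},m_{2i}]$, so that:
\begin{itemize}
\item[(i)] $x_0+a_i$ and $x_0+a_i'$ lie in one good cylinder of generation at most $m_{2i-1}$;
\item[(ii)] $x_0+b_i$ and $x_0+b_i'$ lie in good cylinders of generation at most $m_{2i}$, with slopes $\lambda_i\ne\lambda_i'$;
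\item[(iii)] $|\lambda_i-\lambda_i'|\,\theta^{-m_{2i}}\diam E<1$.
\end{itemize}
Put
$$\Delta_{ij}=\frac{u(x_0+a_i+b_j)\,u(x_0+a_i'+b_j')}{u(x_0+a_i'+b_j)\,u(x_0+a_i+b_j')}.$$
If $i\le j$, all four points lie in the cylinder of (i), so $\Delta_{ij}=1$. If $i>j$, then (ii) gives $\Delta_{ij}=e_{\lambda_j-\lambda_j'}(a_i-a_i')$, and this differs from $1$ by (iii). This contradicts Lemma \ref{order}.

So all good cylinders in some $V_m$ have the same slope. After multiplying $u$ by a character, we may assume that this slope is $0$. Suppose that $u$ is not constant on any $V_{m'}$. Since $u$ is continuous and the good cylinders have dense union, every $V_{m'}$ then contains two cylinders on which $u$ takes different constant values. Repeat the construction with $m_0=m$, using such pairs of cylinders in (ii) and omitting (iii). The matrix
$$\Delta_{ij}=u(x_0+a_i+b_j)/u(x_0+a_i+b_j')$$
again contradicts Lemma \ref{order}. Hence $u$ is affine near $x_0$.
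\end{proof}

\section{When the set carries pseudofunctions}

Now $E\subset\R$ is any compact set, $u$ has bounded powers in $A(E)$, $C=C(u)\ge1$, and $X=X(E)$. The space $A(E)^*$ is a module under $\langle fT,g\rangle=\langle T,fg\rangle$, and $X$ is a submodule. We have $\|T\|=\sup|\widehat T|$ and $\widehat{e_sT}(t)=\widehat T(s+t)$. The support of $T$ as a distribution is the set of common zeros of the $f$ with $fT=0$. If $\supp T\subset[-r,r]$, Bernstein's inequality gives
\begin{equation}\label{bern}
|\widehat T(t)-\widehat T(s)|\le2\pi r\|T\|\,|t-s| .
\end{equation}
So for bounded sequences, weak$^*$ convergence implies locally uniform convergence of the transforms. We write $T_n=u^nT$. Then $\|T\|/C\le\|T_n\|\le C\|T\|$.

A set $P\subset\Z$ is \emph{piecewise syndetic} if there are $\ell$ and finite intervals $J_i$ of lengths tending to infinity such that every block of $\ell$ consecutive integers in $J_i$ meets $P$. If a finite union of sets is syndetic, then one of the sets is piecewise syndetic \cite{Br}.

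The first lemma produces a pseudofunction which returns close to itself, up to a character, with bounded gaps. Its proof borrows the splitting into profiles from the concentration-compactness method \cite{Li}.

\begin{lemma}\label{recur}
Let $S\in X$ be nonzero, and let $0<\varepsilon<1$. There are a nonzero $T\in X$ with $\supp T\subset\supp S$, a syndetic set $\Lambda$, and real numbers $t_n$ such that
$$\|u^ne_{t_n}T-T\|\le\varepsilon\|T\|\qquad(n\in\Lambda).$$
\end{lemma}

\begin{proof}
For nonzero $T\in X$ and $\delta>0$, let $\nu_\delta(T)$ be the supremum, over $n\in\Z$, of the cardinalities of the $1$-separated subsets of $\{t:|\widehat{T_n}(t)|>\delta\}$. This number is finite. Indeed, write $u^n=\sum c_ie_{r_i}$ with $\sum|c_i|\le2C$, and choose $R$ with $|\widehat T|\le\delta/(4C)$ outside $[-R,R]$. If $|\widehat{T_n}(t)|>\delta$, then $\sum_{|t+r_i|\le R}|c_i|\ge\delta/(2\|T\|)$. Summing over a $1$-separated set gives $\nu_\delta(T)\le4C(2R+1)\|T\|/\delta$.

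Fix $\delta=\varepsilon/(4C^3)$. Call $T\in X$ \emph{large} if $\supp T\subset\supp S$ and the set $P(T)=\{n:\|T_n\|\ge1\}$ is piecewise syndetic. Some multiple of $S$ is large. Choose a large $T$ with $\nu_\delta(T)$ minimal. Let $\ell$ and $J_i$ be as in the definition for $P(T)$, and let $G$ be the union of the middle thirds of the $J_i$. We claim that the compact sets
$$W_n=\{t:|\widehat{T_n}(t)|\ge2C\delta\},\qquad n\in G,$$
have bounded diameters.

Suppose instead that $\diam W_{n_j}\to\infty$, with $n_j$ in the middle third of $J_{i_j}$. Then $i_j\to\infty$. Each $W_{n_j}$ lies within distance $1$ of a set of at most $\nu_\delta(T)$ of its points. After passing to a subsequence, we find $k\ge2$ and points $s_{1,j},\dots,s_{k,j}\in W_{n_j}$ whose mutual distances tend to infinity, such that $W_{n_j}$ stays within a bounded distance of these points. We may also assume that
$$e_{s_{l,j}}T_{n_j}\longrightarrow U^l\quad\text{weak}^*\qquad(l=1,\dots,k).$$
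Each $U^l$ is supported in $\supp S$. For every $\delta'>0$, a $1$-separated subset of $\{|\widehat{U^l}|>\delta'\}$ has at most $\nu_{\delta'}(T)$ points, so $U^l\in X$. Also $\|U^l\|\ge2C\delta$, so $\|u^mU^l\|\ge2\delta$ for all $m$.

Fix $l$ and $m$, and let $Q$ be a $1$-separated set on which $|\widehat{u^mU^l}|>\delta$. Take $l'\ne l$ and a point $t'$ where $|\widehat{u^mU^{l'}}|>\delta$. For large $j$, the set $(Q+s_{l,j})\cup\{t'+s_{l',j}\}$ is $1$-separated, and $|\widehat{T_{n_j+m}}|>\delta$ on it. Therefore $\nu_\delta(U^l)\le\nu_\delta(T)-1$, and no $U^l$ is large.

On the other hand, every block of $\ell$ consecutive integers contains an $m$ such that $\|T_{n_j+m}\|\ge1$ for infinitely many $j$. For these $j$ choose $\tau_j$ with $|\widehat{T_{n_j+m}}(\tau_j)|\ge1$. Write $u^m=\sum c_ie_{r_i}$ with $\sum|c_i|\le2C$, so that
$$\widehat{T_{n_j+m}}(\tau_j)=\sum_ic_i\widehat{T_{n_j}}(\tau_j+r_i).$$
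If $\operatorname{dist}(\tau_j,W_{n_j})\to\infty$, dominated convergence bounds the upper limit of the modulus of this sum by $4C^2\delta<1$, which is impossible. So for some $l$ the differences $\tau_j-s_{l,j}$ converge along a subsequence, and $\|u^mU^l\|\ge1$. Thus $\bigcup_lP(U^l)$ is syndetic, and some $U^l$ is large. This contradiction proves the claim.

For $n\in G\cap P(T)$ choose $s_n\in W_n$. The transforms of the $e_{s_n}T_n$ are uniformly bounded, equicontinuous, and smaller than $2C\delta$ in modulus outside a fixed compact interval. So $G\cap P(T)$ splits into finitely many classes, in each of which $\|e_{s_n}T_n-e_{s_m}T_m\|\le4C\delta$. One class $B$ has positive upper Banach density. Since $\|T\|\ge1/C$, we have for $n,m\in B$
$$\|u^{n-m}e_{s_n-s_m}T-T\|\le4C^2\delta\le\varepsilon\|T\| .$$
Take $\Lambda=B-B$.
\end{proof}

We need two facts about a bounded sequence $a(n)$, $n\in\Z$. It is weakly almost periodic if the two iterated limits of $a(n_i+m_j)$ agree whenever both exist \cite{Gr}. In that case the means $\widetilde a(\zeta)=\lim\frac1N\sum_{n=1}^N\bar\zeta^na(n)$ exist for $\zeta\in\T$, and the mean of $|a|^2$ exists and equals $\sum_\zeta|\widetilde a(\zeta)|^2$ \cite{Eb}.

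\begin{lemma}\label{eigen}
For every nonzero $S\in X$ there are a nonzero $V\in X$ with $\supp V\subset\supp S$, and $\zeta\in\T$, $\lambda\in\R$, such that $uV=\zeta e_\lambda V$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{recur} with $\varepsilon=1/(6C)$. Multiplying $T$ by a character and a scalar, we may assume that $\widehat T(0)=\|T\|=1$. Put $v_n=u^ne_{t_n}$. Every product of the $v_n$ and their conjugates has norm at most $C$. So for $n,m,k\in\Lambda$ we have $\|v_nv_m\bar v_kT-T\|\le3C\varepsilon=1/2$, and hence
$$|\widehat{T_{n+m-k}}(t_n+t_m-t_k)|\ge1/2 .$$
Each $\widehat{T_j}$ vanishes at infinity. Thus $t_n+t_m-t_k$ stays bounded when $n+m-k$ does. Extend $t_n$ to $\Z$ by using a nearest point of $\Lambda$. Then $t_{n+m}-t_n-t_m$ is bounded, so $t_n=-\lambda n+O(1)$ for some $\lambda$.

Put $w=ue_{-\lambda}$. For $n\in\Lambda$ we have $|\langle T,w^ne_{t_n+\lambda n}\rangle|\ge5/6$. By \eqref{bern} and the pigeonhole principle, there is $r\in\R$ such that $a(n)=\langle T,w^ne_r\rangle$ has modulus at least $1/2$ on a set of positive integers of positive upper density.

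Write $w^n=\int e_t\,d\sigma_n(t)$ with $\|\sigma_n\|\le2C$. Then
$$a(n+m)=\iint\widehat T(r+s+t)\,d\sigma_n(s)\,d\sigma_m(t).$$
Given sequences $n_i,m_j$, pass to subsequences along which $\sigma_{n_i}\to\sigma$ and $\sigma_{m_j}\to\sigma'$ weak$^*$ in $C_0(\R)^*$. Since $\widehat T\in C_0(\R)$, both iterated limits of $a(n_i+m_j)$ equal the same integral with respect to $\sigma\times\sigma'$. So $a$ is weakly almost periodic, and $\widetilde a(\zeta)\ne0$ for some $\zeta$.

Let $f_N=\frac1N\sum_{n=1}^N(\bar\zeta w)^n$. Taking a weak$^*$ limit of the measures which represent the $f_N$, we find $h\in A(E)$ such that, along a subsequence, $\langle U,f_N\rangle\to\langle U,h\rangle$ for every $U\in X$. Put $V=hT$. Then $\widehat V(r)=\widetilde a(\zeta)\ne0$. Since $\|(w-\zeta)f_N\|\le2C/N$, we have for every $g\in A(E)$
$$\langle(w-\zeta)V,g\rangle=\langle(w-\zeta)gT,h\rangle=\lim\langle gT,(w-\zeta)f_N\rangle=0 .\qedhere$$
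\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Say that $\zeta e_\lambda$ \emph{occurs} in an open interval $J$ if $uV=\zeta e_\lambda V$ for some nonzero $V\in X$ supported in $J$. In that case $u=\zeta e_\lambda$ on $\supp V$, and we can normalize $V$ so that $\widehat V(0)=\|V\|=1$. If $J$ meets $K(E)$, a smooth cutoff gives a nonzero element of $X$ supported in $J$. By Lemma \ref{eigen}, some affine function then occurs in $J$.

Suppose that $k$ distinct slopes $\lambda_1,\dots,\lambda_k$ occur, with normalized $V^1,\dots,V^k$. Up to unimodular constants, the transforms of the $u^{-n}V^l$ are the translates $\widehat{V^l}(t-n\lambda_l)$. Hence $\|u^{-n}\sum V^l\|\to1$ as $n\to\infty$. Since $\|\sum V^l\|=k$, we get $k\le C$.

Let $x_0\in K(E)$. Suppose that only one affine function occurs in some interval $J$ containing $x_0$. Then $u$ agrees with it on a dense subset of $J\cap K(E)$, hence on all of $J\cap K(E)$. It remains to exclude the possibility that two different affine functions occur in every interval containing $x_0$.

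In that case, since there are finitely many slopes, one pair of slopes $(\lambda,\lambda')$ serves for arbitrarily small intervals. We may assume that $x_0=0$ and $\lambda=0$. Choose inductively normalized $V^i,U^i\in X$ with
$$uV^i=\zeta_iV^i,\qquad uU^i=\zeta_i'e_{\lambda'}U^i,\qquad(\zeta_i,0)\ne(\zeta_i',\lambda'),$$
and numbers $1=R_0<R_1<\cdots$, so that $|\widehat{V^i}(t)-\widehat{U^i}(t)|\le2^{-i}$ unless $R_{i-1}<|t|\le R_i$. For $|t|\le R_{i-1}$ this follows from \eqref{bern} if the supports are close enough to $0$. For $|t|>R_i$ it holds once $R_i$ is large. Thus $\sum_i|\widehat{V^i}(t)-\widehat{U^i}(t)|\le3$ for all $t$, and so
$$\sum_i\big|1-(\bar\zeta_i\zeta_i')^n\,\widehat{U^i}(n\lambda')\big|=\sum_i|\langle V^i-U^i,u^n\rangle|\le3C\qquad(n\in\Z).$$
For each $i$ the Ces\`aro means of $(\bar\zeta_i\zeta_i')^n\widehat{U^i}(n\lambda')$ tend to $0$, whether $\lambda'\ne0$, or $\lambda'=0$ and $\zeta_i\ne\zeta_i'$. Averaging over $n$ and keeping more than $3C$ terms of the sum gives a contradiction.
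\end{proof}

The bound on the number of slopes is sharp. If $E$ consists of $k$ intervals which are short compared with the distances between them, their indicators have norm close to $1$. A function with a different slope on each interval then has $C(u)\le k+\varepsilon$.

\section{Applications}

We identify $E_\xi$ with $\{0,1\}^{\mathbb N}$, and write $\bar\varepsilon$ for the sequence obtained from $\varepsilon$ by exchanging $0$ and $1$. The next statement contains Theorem \ref{B}.

\begin{theorem}
A homeomorphism $\omega\colon E_\xi\to E_\eta$ induces an isomorphism of $A(E_\eta)$ onto $A(E_\xi)$ if and only if $\xi=\eta$ and $E_\xi$ has a finite partition into cylinders on each of which $\omega$ has the form $w\varepsilon\mapsto w'\varepsilon$ or $w\varepsilon\mapsto w'\bar\varepsilon$, with finite words $w,w'$.
\end{theorem}

\begin{proof}
Such a homeomorphism and its inverse are locally affine, so the condition is sufficient. Conversely, Theorem \ref{A} partitions $E_\xi$ into cylinders $V$ on which $\omega(x)=ax+b$, with $a\ne0$. The set $\omega(V)$ is a finite union of cylinders of $E_\eta$. With finitely many exceptions, the lengths of the gaps of $V$ are the numbers $(1-2\xi)\xi^k$, and those of $\omega(V)$ are the numbers $(1-2\eta)\eta^k$. So the progressions $|a|(1-2\xi)\xi^k$ and $(1-2\eta)\eta^k$ have a common tail. This gives $\xi=\eta$ and $|a|=\xi^m$ for some $m\in\Z$.

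For large $k$, cutting a clopen subset of $E_\xi$ at all its gaps longer than $(1-2\xi)\xi^k$ leaves exactly its cylinders of generation $k$. Hence $\omega$ maps each cylinder of generation $k$ in $V$ affinely onto a cylinder of generation $k+m$. The two forms correspond to the two signs of $a$.
\end{proof}

So the algebras $A(E_\xi)$ are pairwise nonisomorphic, but they all have the same automorphism group. It is generated by Thompson's group $V$ and the reflections of cylinders. Groups of this kind were obtained by Funar and Neretin \cite{FN} as groups of diffeomorphisms of Cantor sets.

Our last result concerns arbitrary compact sets. The \emph{Fourier dimension} of $E$ is the supremum of those $s\in[0,1]$ for which $E$ carries a probability measure $\mu$ with $\widehat\mu(t)=O(|t|^{-s/2})$.

\begin{theorem}
Let $E,F\subset\R$ be compact, and let $\omega\colon E\to F$ induce an isomorphism $H$ of $A(F)$ onto $A(E)$. Then $\omega$ restricts to a locally affine homeomorphism of $K(E)$ onto $K(F)$. The sets $E$ and $F$ have the same Fourier dimension. If one of them has positive Lebesgue measure, or carries a nonzero Rajchman measure, or is an $M_1$-set, then the same is true of the other.
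\end{theorem}

\begin{proof}
Choose $t>0$ with $t\diam F<1$. Then $u=e_t\circ\omega$ is injective and has bounded powers, and the $e_{nt}$, $n\in\Z$, span a dense subspace of $A(F)$. By Theorem \ref{C}, $\omega$ is locally affine on $K(E)$. Its slopes there are nonzero, because $K(E)$ has no isolated point.

Let $V\in X(E)$ be nonzero with $uV=\zeta e_\lambda V$. Its support is not a single point, so $\lambda\ne0$. Hence $\langle H^*V,e_{nt}\rangle=\zeta^n\widehat V(n\lambda)\to0$ as $|n|\to\infty$. It follows that $e_{nt}H^*V\to0$ weak$^*$, and therefore uniformly on the compact set $\{e_s:0\le s\le t\}$. Thus $H^*V\in X(F)$, and its support is $\omega(\supp V)$. By Lemma \ref{eigen}, the supports of such $V$ have dense union in $K(E)$. So $\omega(K(E))\subset K(F)$, and the same argument applies to $\omega^{-1}$.

A Rajchman probability measure $\mu$ on $E$ is supported in $K(E)$. Its image under $\omega$ is therefore a finite sum of invertible affine images of measures $g\mu$ with $g\in C_c^\infty(\R)$. This image is a Rajchman probability measure on $F$. It is absolutely continuous if $\mu$ is, and its transform is $O(|t|^{-s/2})$ if that of $\mu$ is. The remaining assertions follow by symmetry.
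\end{proof}

\end{document}
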